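\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\title[Critical finitely dependent colorings]{Critical finitely dependent colorings\\ are not unique}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\nn}{\mathsf n}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\df}[1]{\textbf{\boldmath #1}}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}

\begin{abstract}
Holroyd and Liggett constructed a stationary $1$-dependent $4$-coloring and a stationary $2$-dependent $3$-coloring of the integers. These parameters cannot be lowered, and each process has been conjectured to be the only one of its kind. We disprove both conjectures. In each case there is a continuum of such colorings, all reversible and symmetric in the colors. There is also a stationary $2$-dependent $3$-coloring in which a color has density greater than $1/3$. The cylinder probabilities are singular integrals against a measure on the sphere. Area measure gives the known $3$-coloring, and new ones arise on adding three orthogonal great circles.

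We also prove that both Holroyd--Liggett colorings are finitary factors of independent variables with exponential tails, disproving a further conjecture about these parameters.
\end{abstract}

\maketitle

\section{Introduction}

Local constraints tend to transmit information, while finite dependence forbids any transmission beyond a fixed distance. Proper coloring of the integers is the simplest setting in which the two compete. A process $X=(X_i)_{i\in\Z}$ with values in $[q]:=\{1,\dots,q\}$ is a \df{$q$-coloring} if neighboring values differ almost surely. It is \df{stationary} if its law is shift-invariant, and a stationary process is \df{$k$-dependent} if $(X_i)_{i<0}$ is independent of $(X_i)_{i\ge k}$. We call it \df{reversible} if its law is invariant under reflecting $\Z$, and \df{symmetric} if its law is invariant under permuting the colors.

Two colors never suffice for a stationary $k$-dependent coloring, and Schramm ruled out $(k,q)=(1,3)$; see \cite{hsw}. The main theorem of Holroyd and Liggett \cite{hl} supplies one example for each of the two \df{critical} pairs $(k,q)=(1,4),(2,3)$. We call these examples the \df{standard} colorings.

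Away from the critical pairs there are now several constructions. Symmetric $1$-dependent colorings with $q\ge5$ appear in \cite{hl2}, and Holroyd, Hutchcroft and Levy \cite{hhl} placed them in a larger family based on Mallows permutations. Recently Flin, Li and Suomela \cite{fls} found a quite different $1$-dependent coloring, with $20000$ colors. At the critical pairs, to our knowledge, no second example has been found. Holroyd and Liggett proved that in every stationary $1$-dependent $4$-coloring the locations of a single color have the same law, and they conjectured that the coloring itself is unique \cite[Problem (i)]{hl}. They also asked about the $3$-coloring, and uniqueness in both cases is predicted in \cite{hhl}. We show that it fails in both.

\begin{thm}\label{main}
For every sufficiently small $\delta\ge0$ there are a stationary $2$-dependent $3$-coloring $Y$ and a stationary $1$-dependent $4$-coloring $X$ of $\Z$, both reversible and symmetric, such that
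\[
\P(Y_1=Y_3)=\frac25+\delta,\qquad
\P(X_1=X_3,\ X_2=X_4)=\frac1{20}+\frac\delta8.
\]
\end{thm}

The standard colorings have $\delta=0$. Thus, whenever a stationary $k$-dependent $q$-coloring exists, there is a continuum of them. With three colors, even the one-site marginals can vary.

\begin{thm}\label{marginals}
For every sufficiently small $\delta\ge0$ there is a stationary $2$-dependent $3$-coloring of $\Z$ whose colors have probabilities $\frac13+\delta$, $\frac13+\delta$ and $\frac13-2\delta$.
\end{thm}

In particular, a stationary $2$-dependent subset of $\Z$ with no two adjacent elements can have density greater than $1/3$. Problem (iii) of \cite{hl} asks whether $1/3$ is the maximum.

A second conjecture about the critical pairs concerns coding. A process is a \df{finitary factor} of an i.i.d.\ process $U$ if it is a shift-equivariant function of $U$ whose value at $0$ is determined by $U_{-R},\dots,U_R$, for an almost surely finite \df{coding radius} $R$. Every stationary finitely dependent coloring is such a factor \cite{spinka}. For non-critical pairs there are colorings for which $R$ has exponential tails \cite{hhl}, but the coding of the standard $4$-coloring in \cite{h} has $\E R=\infty$. It is conjectured in \cite{hhl}, following \cite{h}, that $\E R<\infty$ is impossible at the critical pairs. The standard colorings are themselves counterexamples.

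\begin{thm}\label{finitary}
Each standard coloring is a function of a stationary countable-state Markov chain whose return times have exponential tails. Each is a finitary factor of an i.i.d.\ process with a coding radius that has exponential tails.
\end{thm}

The first assertion answers the remaining part of \cite[Problem (ii)]{hl}.

Here is the construction behind Theorems \ref{main} and \ref{marginals}. Put
\[
\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad
\sigma_2=\begin{pmatrix}0&-\ii\\ \ii&0\end{pmatrix},\quad
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad \sigma_4=I,
\]
and write $[\zeta,\eta]=\zeta_1\eta_2-\zeta_2\eta_1$ for $\zeta,\eta\in\C^2$. The kernel
\[
h_{ab}(\zeta,\eta):=\frac{[\zeta,\sigma_a\sigma_b\eta]}{[\eta,\zeta]},\qquad a,b\in[4],
\]
depends only on the lines through $\zeta$ and $\eta$, that is, on two points of the Riemann sphere. For a measure $\nu$ on the sphere, let $H_{ab}$ be the operator $f\mapsto\int h_{ab}(\cdot,\eta)f(\eta)\,d\nu(\eta)$, with principal values where necessary. For $x\in[3]^n$ define
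\begin{equation}\label{def}
P_\nu(x):=-\int H_{4x_1}H_{x_1x_2}\cdots H_{x_n4}1\;d\nu .
\end{equation}
For the measures that we use, the identities required of a stationary $2$-dependent $3$-coloring take only a few lines to check. The difficulty is nonnegativity. We prove it when $\nu$ consists of three orthogonal great circles of equal mass, together with enough area measure. We do not compute how much is enough, so the range of $\delta$ is not explicit.

Section \ref{s:kernels} contains the identities. In Section \ref{s:colorings} we deduce Theorems \ref{main} and \ref{marginals} from nonnegativity, whose proof occupies Sections \ref{s:circles}--\ref{s:long}. Section \ref{s:markov} proves Theorem \ref{finitary} and is independent of the construction. We end with some open problems.

\section{Kernels}\label{s:kernels}

A word is \df{proper} if its adjacent letters differ. We write $\widehat x_i$ for $x$ with its $i$th letter deleted, and $*$ for a letter that is summed over $[3]$. Let $B(x)$ be the number of orders in which the letters of $x$ can be inserted, starting from the empty word, so that the word is always proper. Under a standard coloring, words of a given length have probabilities proportional to $B$; for $q=3$ the probability of $x\in[3]^n$ is $2B(x)/(n+2)!$ \cite{hl}.

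Identify the Riemann sphere with the unit sphere in $\mathbb R^3$ by the coordinates $\nn_a(\zeta)=\zeta^*\sigma_a\zeta/\zeta^*\zeta$, $a\in[3]$. Let $e_1,e_2,e_3$ be the coordinate vectors, and $A$ the uniform probability measure on the sphere. A circle $\gamma$ on which $\nn_a$ is constant has \df{axis} $a$, and its $+$ side is the one where $\nn_a$ is larger.

Fix $\eps\in[0,\frac14]$. Let $\mu$ be the sum of the uniform measures on the three equators $\{\nn_a=0\}$, each of mass $1$, and on the two circles $\{\nn_3=\pm\frac12\}$, each of mass $\eps$. (The last two are needed only for Theorem~\ref{marginals}.) Write $\lambda_\gamma$ for the mass of $\gamma$, and $\Gamma$ for the union of the circles. Throughout, $\nu$ is $LA$ or $\mu+LA$ with $L\ge0$, and $|\nu|$ is its total mass.

The matrices $\sigma_1,\sigma_2,\sigma_3$ act as half-turns about the axes, and $\zeta\mapsto(-\bar\zeta_2,\bar\zeta_1)$ is the antipodal map. We call these four maps the \df{symmetries}. They preserve $\mu$ and $A$. For a symmetry $g$, define signs by $g\sigma_a=\epsilon_g(a)\sigma_ag$. Then
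\begin{equation}\label{equiv}
h_{ab}(g\zeta,g\eta)=\epsilon_g(a)\epsilon_g(b)\,h_{ab}(\zeta,\eta),
\end{equation}
with the right side conjugated when $g$ is antipodal. Note also that $h_{aa}=-1$, and that $h_{ab}(\eta,\zeta)=-h_{ab}(\zeta,\eta)$ for $a\ne b$.

We use the following standard facts about Cauchy integrals \cite{bk,vekua}. Call a function on $\Gamma$ \df{regular} if it lies in $L^p(\Gamma)$ for all $p<\infty$ and is locally H\"older away from the points where circles cross. Call a function off $\Gamma$ regular if it lies in $L^p(A)$ for all $p<\infty$ and, away from the crossings, is locally H\"older up to $\Gamma$ from each side. The operators $H_{ab}$ preserve the class of functions that are regular both on and off $\Gamma$, and their transposes have the transposed kernels. The principal value integral along $\Gamma$ is bounded on $L^2(\Gamma)$. If $X$ is a traceless $2\times2$ matrix, then by the Plemelj formula the boundary values of $\int\frac{[\zeta,X\eta]}{[\eta,\zeta]}f(\eta)\,d\mu(\eta)$ on a circle $\gamma$ with axis $a$ are
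\begin{equation}\label{plemelj}
(\text{principal value})\ \pm\ \lambda_\gamma\frac{[\zeta,X\zeta]}{\xi_a(\zeta)}f(\zeta),
\qquad \xi_a(\zeta):=[\zeta,\sigma_a\zeta].
\end{equation}
Finally, a regular function that is holomorphic off $\Gamma$ and has no jump extends holomorphically across $\Gamma$. Indeed, Morera's theorem applies away from the crossings, and an isolated square-integrable singularity is removable.

\begin{lemma}\label{signed}
The function $P=P_\nu$ is real, vanishes on improper words, and satisfies
\[
P(\emptyset)=|\nu|^2,\quad P(x*)=P(*x)=|\nu|P(x),\quad P(x{*}{*}y)=P(x)P(y).
\]
It is invariant under reversing words, and also under permuting colors if $\eps=0$ or $\nu=LA$.
\end{lemma}

\begin{proof}
We have $\sum_{b=1}^4\sigma_bN\sigma_b=0$ for every traceless $N$. Taking $N$ to be the map $\theta\mapsto[\eta,\theta]\eta$ gives $\sum_{b=1}^4h_{ab}(\zeta,\eta)h_{bc}(\eta,\theta)=0$. Therefore
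\begin{equation}\label{star}
\sum_{b\in[3]}H_{ab}H_{bc}=-H_{a4}H_{4c},\qquad
\sum_{b,c\in[3]}H_{ab}H_{bc}H_{cd}=H_{a4}H_{44}H_{4d}.
\end{equation}
Since $H_{aa}f=-\int f\,d\nu$, the displayed identities follow. If $x_j=x_{j+1}=a$, then $P(x)$ has the factor $\int H_{4x_1}\cdots H_{x_{j-1}a}1\,d\nu$. By \eqref{equiv}, a half-turn about an axis other than $a$ changes the sign of this factor, so it is zero. The antipodal map shows that $P$ is real.

To reverse a proper word of length $n\ge1$, transpose the $n+1$ operators, and use $\sigma_a\sigma_b=-\sigma_b\sigma_a$ in the $n-1$ inner ones. The signs cancel. Lastly, every permutation of $\sigma_1,\sigma_2,\sigma_3$ is realized up to signs by conjugation in $SU(2)$. The corresponding rotation permutes the equators, and the signs cancel because each letter contributes its matrix twice.
\end{proof}

Write $\chi_L:=P_{LA}$. The next lemma identifies $\chi_1$ as the standard $3$-coloring.

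\begin{lemma}\label{area}
For $x\in[3]^n$ we have $\chi_L(x)=2B(x)L^{n+2}/(n+2)!$. In particular $\chi_L\ge0$, and if $x$ is proper and nonempty then
\begin{equation}\label{rec}
\partial_L\chi_L(x)=\sum_{i=1}^n\chi_L(\widehat x_i).
\end{equation}
\end{lemma}

\begin{proof}
By homogeneity take $L=1$. We have
\[
h_{ab}(\zeta,\eta)h_{bc}(\eta,\theta)
=h_{ab}(\zeta,\eta)h_{bc}(\zeta,\theta)+h_{ab}(\zeta,\theta)h_{bc}(\eta,\theta)+h_{ac}(\zeta,\theta).
\]
To check this, write $X=\sigma_a\sigma_b$ and $Y=\sigma_b\sigma_c$ in the basis $\zeta,\theta$, and put $\eta=z\zeta+\theta$. Both sides equal $(X_{21}z+X_{22})(Y_{22}-Y_{12}/z)$. Let $N_{ab}$ be multiplication by $H_{ab}1$. Integrating over $\eta$ gives, for $b\ne c$,
\[
H_{ab}H_{bc}=N_{ab}H_{bc}-H_{ab}N_{bc}+H_{ac}.
\]
For proper $x$, apply this to each of the $n$ adjacent pairs of operators in \eqref{def}, and add. The terms containing $N$ telescope, and the two that survive each equal $-\chi_1(x)$. Thus $(n+2)\chi_1(x)=\sum_i\chi_1(\widehat x_i)$. Since $B(x)=\sum_iB(\widehat x_i)$, the lemma follows by induction.
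\end{proof}

\section{The colorings}\label{s:colorings}

The main work of the article is the proof of the following.

\begin{prop}\label{positive}
For all sufficiently large $L$, we have $P_{\mu+LA}(x)\ge0$ for every word $x$.
\end{prop}

To tell the resulting processes apart, we solve a scalar jump problem. For $b\in[3]$ we want a function $\varphi_b(t;\zeta)$, holomorphic for $\zeta\notin\Gamma$, whose boundary values on each circle $\gamma$, of axis $a$, satisfy
\begin{equation}\label{scalar}
(1-\lambda_\gamma t\,\xi_b/\xi_a)\varphi_{b,+}=(1+\lambda_\gamma t\,\xi_b/\xi_a)\varphi_{b,-}.
\end{equation}
Write $\jb t:=\sqrt{1+t^2}$ and $r=r(t):=t/(1+\jb t)$, so that $t=2r/(1-r^2)$. If $\{a,b,c\}=[3]$, let $y=(\nn_b\pm\ii\nn_c)/(1+\nn_a)$, with the sign that makes $y$ holomorphic. Then $\xi_b/\xi_a=(y-y^{-1})/2$. (For $(a,b)=(3,1)$ we have $y=\zeta_2/\zeta_1$, and the other cases follow by rotation.) Hence
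\[
1\mp t\,\xi_b/\xi_a=\frac{(1\mp ry)(1\pm r/y)}{1-r^2}.
\]
We may therefore take $\varphi_b(t;\zeta):=\prod_\gamma\varphi_b^\gamma(\lambda_\gamma t;\zeta)$, where on the $\pm$ side of $\gamma$,
\begin{equation}\label{phi}
\varphi_b^\gamma(t;\zeta):=\Bigl(\frac{1+t}{1-t}\Bigr)^{\pm1/2}\ \text{ if }a=b,\qquad
\varphi_b^\gamma(t;\zeta):=\frac{1+ry^{\pm1}}{1-ry^{\pm1}}\ \text{ if }a\ne b.
\end{equation}

\begin{lemma}\label{onecolor}
Let $\nu=\mu+LA$ and $b\in[3]$. Then $-P_\nu(b)$ and $P_\nu(b{*}b)$ are the coefficients of $t^3$ and $t^5$ in
\[
\tanh\Bigl(Lt+\sum_{\gamma\text{ of axis }b}\artanh(\lambda_\gamma t)+\sum_{\text{other }\gamma}\arsinh(\lambda_\gamma t)\Bigr).
\]
\end{lemma}

\begin{proof}
We work with formal power series in $t$. Put $K=H_{4b}=H_{b4}$, $f=(1-tK)^{-1}1$ and $V=t\int f\,d\nu$. By \eqref{star}, the two quantities in question are the coefficients of $t^3$ and $t^5$ in $V$.

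For $b=3$ and affine coordinates $z,z'$, the kernel $h_{4b}$ is $(z+z')/(z-z')$. Its average over a circle of axis $b$ is thus $\pm1$ on the $\pm$ side, and so $\int h_{4b}(\zeta,\cdot)\,dA=\nn_b(\zeta)$. Since $f=1+tKf$, it follows that $\bar\partial f=Ltf\,\bar\partial\nn_b$ off $\Gamma$. By \eqref{plemelj}, the boundary values of $f$ satisfy \eqref{scalar}. Hence $fe^{-Lt\nn_b}/\varphi_b$ is holomorphic with no jump, so it is constant. In particular the coefficients of $f$ are bounded.

As $\zeta\to\pm e_b$ transversally to the equators, $h_{4b}(\zeta,\cdot)\to\pm1$ in $L^1(\nu)$, so $f(\zeta)\to1\pm V$. Therefore
\[
\frac{1+V}{1-V}=e^{2Lt}\frac{\varphi_b(t;e_b)}{\varphi_b(t;-e_b)}.
\]
Now use \eqref{phi}, noting that $y(\pm e_b)=\pm1$ and $(1+r)/(1-r)=e^{\arsinh t}$.
\end{proof}

The $4$-colorings come from the $3$-colorings by a simple transformation.

\begin{lemma}\label{four}
Let $Y$ be a stationary $2$-dependent $3$-coloring, whose colors we identify with the nonzero elements of $(\Z/2\Z)^2$. Given $Y$, choose independently $X_0$ uniform in this group, and each increment $X_i-X_{i-1}$ uniform on the two elements other than $0$ and $Y_i$. Then $X$ is a stationary $1$-dependent $4$-coloring, and
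\[
\P(X_1=X_3,\ X_2=X_4)=\tfrac18\,\P(Y_1=Y_3).
\]
If $Y$ is reversible and symmetric then so is $X$.
\end{lemma}

\begin{proof}
Clearly $X$ is a stationary coloring, and
\[
\P\bigl[(X_0,\dots,X_n)=x\bigr]=2^{-n-2}\,\P\bigl[x_i-x_{i-1}\notin\{0,Y_i\}\text{ for }1\le i\le n\bigr].
\]
Sum over $x_j$, where $0<j<n$. The conditions on $x_j$ say that it avoids the lines $x_{j-1}+\{0,Y_j\}$ and $x_{j+1}+\{0,Y_{j+1}\}$. These are not parallel, so exactly one $x_j$ qualifies. The remaining conditions involve $(Y_i)_{i<j}$ and $(Y_i)_{i>j+1}$, which are independent. The sum is therefore the product of the probabilities of $x_0\cdots x_{j-1}$ and $x_{j+1}\cdots x_n$, which proves $1$-dependence.

Three consecutive increments of $X$ can agree only if the corresponding values of $Y$ omit a color, and they then agree with probability $1/8$. The last assertion holds because every permutation of $(\Z/2\Z)^2$ is affine.
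\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{marginals}]
The case $\delta=0$ follows from Lemmas \ref{signed}, \ref{area} and \ref{four}. Let $\nu=\mu+LA$ with $L$ large. By Lemma \ref{signed}, Proposition~\ref{positive} and Kolmogorov's theorem, the numbers $P_\nu(x)/|\nu|^{n+2}$ for $x\in[3]^n$ are the cylinder probabilities of a stationary reversible $2$-dependent $3$-coloring $Y$.

If $\eps=0$ then $Y$ is symmetric, and the argument of $\tanh$ in Lemma~\ref{onecolor} is $(L+3)t+\frac7{20}t^5+O(t^7)$. Hence
\[
\P(Y_1=Y_3)=\frac25+\frac{21}{20(L+3)^5}.
\]
With Lemma \ref{four} this gives Theorem \ref{main}. If $\eps=\frac14$ then Lemma \ref{onecolor} gives the marginals in Theorem \ref{marginals}, with $\delta=\eps^3/(3|\nu|^3)$.
\end{proof}

\section{Removing the circles}\label{s:circles}

We now express $P_{\mu+LA}(x)$ as a signed combination of the standard probabilities of subsequences of $x$. From here to the end of Section \ref{s:long}, the letters $C$ and $\kappa$ denote positive constants that may change from line to line, but never depend on $x$ or $L$.

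Fix a proper word $x\in[3]^n$ with $n\ge1$. Put $m=n+1$ and $x_0=x_m=4$. Divide $\{1,\dots,n\}$ into intervals from left to right, making each as long as possible subject to containing at most two colors. These intervals, together with $\{0\}$ and $\{m\}$, are the \df{runs}. The only possible singleton runs are $\{0\}$, $\{n\}$ and $\{m\}$. Any other run omits one color of $[3]$, called its \df{type}, and the next run begins with that color unless it is $\{m\}$.

For $i<j$, let $d(i,j)$ be the number of boundaries between runs that separate $i$ from $j$. Let $i^-$ and $i^+$ be the numbers of elements before and after $i$ in its run, and put
\[
w(k):=(k+1)^{-1/2},\qquad W(i,j):=w(i^+)\,w(j^-).
\]
For any run $R$, and any word of length one or two that occurs in it,
\begin{equation}\label{conv}
\sum_{l\in R}w(l^-)w(l^+)\le\pi,\qquad \sum_{[l,l']}w(l^-)w(l'^{\,+})\ge\frac12,
\end{equation}
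where the second sum is over the occurrences of that word in $R$. The first bound is by comparison with an integral, and the second follows from $w(k)w(k')\ge2/(k+k'+2)$.

Call an upper triangular matrix $G$, indexed by $\{0,\dots,m\}$, \df{tame} if it vanishes within runs and $|G(i,j)|\le C^{d(i,j)}W(i,j)$. By \eqref{conv}, sums and products of tame matrices are tame, and so is $(I+G)^{-1}-I$. Tameness is also preserved on multiplying by a matrix that has bounded entries and is supported on the pairs $(i,i+1)$ within runs.

For $J=\{j_1<\dots<j_k\}\subseteq\{1,\dots,n\}$ and a matrix $\Psi$, write
\[
x_J:=x_{j_1}\cdots x_{j_k},\qquad \Psi[J]:=\Psi(0,j_1)\Psi(j_1,j_2)\cdots\Psi(j_k,m).
\]

\begin{prop}\label{weights}
There are real strictly upper triangular matrices $\Psi_s$, $s\ge0$, vanishing when $x_i=x_j$, such that
\begin{equation}\label{flow}
\partial_s\Psi_s(i,j)=\ind[x_i\ne x_j]\sum_{i<l<j}\Psi_s(i,l)\Psi_s(l,j)
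\end{equation}
and the following hold.
\begin{enumerate}[\rm(i)]
\item The difference $P_{\mu+(s+L)A}(x)-\sum_J\Psi_s[J]\chi_L(x_J)$ is a polynomial in $L$ of degree at most $2$.
\item Within a run, $\Psi_s(i,j)=\ind[j=i+1]$. The remaining entries form a tame matrix, with $C$ depending on $s$.
\item For each $d\ge1$ there are $s_d,\kappa>0$, independent of $x$, such that $\Psi_s(i,j)\ge\kappa W(i,j)$ whenever $s\ge s_d$, $d(i,j)=d$ and $x_i\ne x_j$.
\end{enumerate}
\end{prop}

In this section we construct $\Psi_s$ and prove (i) and (ii). The method, of describing the resolvent of a Cauchy kernel by a matrix jump problem, is that of Its, Izergin, Korepin and Slavnov \cite{iiks}. We begin with bounds on the scalar solution. Put
\[
\Delta:=\bigl\{t:|t|<2,\ t^4\ne1,\ |\arg(1-t^4)|<\tfrac{3\pi}4\bigr\},\qquad \omega(t):=|1-t^4|^{-1/2}.
\]
We use the Flajolet--Odlyzko transfer theorem \cite[Theorems VI.3 and VI.5]{fs} in the following form. If $F$ is analytic on $\Delta$, then
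\begin{equation}\label{transfer}
|F|\le\omega\ \Rightarrow\ \bigl|[t^k]F\bigr|\le Cw(k),\qquad
|F|\le\omega^2\ \Rightarrow\ \bigl|[t^k]F\bigr|\le C,
\end{equation}
with $C$ absolute. For several variables we apply this one variable at a time.

\begin{lemma}\label{sup}
Let $\varphi_{b,*}$ be the common value of the two sides of \eqref{scalar}. Then $|\varphi_b^{\pm1}|\le C\omega(t)$ and $|\varphi_{b,*}^{-1}|\le C\omega(t)$, uniformly in $t\in\Delta$ and $\zeta$.
\end{lemma}

\begin{proof}
The closure of $\Delta$ meets the rays $\pm\ii[1,\infty)$ only at $\pm\ii$, and near these points $|\arg(1+t^2)|<7\pi/8$. So $\operatorname{Re}\jb t\ge\kappa|\jb t|$ on $\Delta$. Since $1-|r|^4=4\operatorname{Re}\jb t/|1+\jb t|^2$, we get $1-|r|\ge\kappa/\omega(t)$.

The circles of mass $\eps$ contribute factors bounded away from $0$ and $\infty$, because $\sqrt3\,|r(\eps t)|<\frac12$. Up to such factors, each function in the statement is a product of terms $(1\pm t)^{1/2}$ and $1\pm ry^{\pm1}$, with $|y^{\pm1}|\le1$, and their reciprocals. Each term has modulus between $\kappa/\omega(t)$ and $C$, so it suffices to see that at most one is near zero. A term of the first kind is small only for $t$ near $\pm1$. A term of the second kind, from the equator of axis $a$, is small only if $t$ and $r$ are near $\pm\ii$ and $\zeta$ is near $\pm e_c$, where $c\ne a,b$. These points differ for the two equators concerned. The two terms from one equator are $1\pm ry^{\pm1}$ with the same power of $y$, or else $1+ry$ and $1+r/y$. They cannot both be small when $r^2$ is near $-1$.
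\end{proof}

Let $h(\zeta,\eta)$ and $T(\zeta)$ be the matrices whose only nonzero entries, in positions $(j-1,j)$, are $h_{x_{j-1}x_j}(\zeta,\eta)$ and $[\zeta,\sigma_{x_{j-1}}\sigma_{x_j}\zeta]$ respectively. On a circle $\gamma$ of axis $a$ put $M=\lambda_\gamma T/\xi_a$, and consider the jump condition
\begin{equation}\label{jump}
(I-M)\Phi_+=(I+M)\Phi_-.
\end{equation}
Call a matrix function \df{equivariant} if its $(i,j)$ entry transforms under the symmetries as $h_{x_ix_j}$ does in \eqref{equiv}. The \df{base points} are the eight points $(\pm1,\pm1,\pm1)/\sqrt3$, which lie off $\Gamma$. Write $T=T^0+T^1$, where $T^0$ is the part within runs, and similarly $M=M^0+M^1$.

\begin{lemma}\label{solution}
There is a regular, equivariant, upper unitriangular solution $\Phi$ of \eqref{jump}, holomorphic off $\Gamma$, such that $\Phi^{-1}T\Phi-T^0$ is tame at each base point.
\end{lemma}

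\begin{proof}
On a run of type $b$ we have $T^0=\xi_bZ$, where $Z$ has entries $\pm\ii$ just above the diagonal and zeros elsewhere. Let $\varphi$ be block diagonal, equal to $\varphi_b(Z;\zeta)$ on such a run and to $1$ on singletons. By \eqref{scalar}, $\varphi_*:=(I-M^0)\varphi_+=(I+M^0)\varphi_-$. From \eqref{phi}, the half-turn about axis $b$ fixes $\varphi_b$, the other half-turns have the effect of $t\mapsto-t$, and the antipodal map gives $\overline{\varphi_b(-\bar t;\zeta)}$. Thus $\varphi$ is equivariant.

For $\Phi=\varphi\Theta$, condition \eqref{jump} reads
\[
\Theta_+-\Theta_-=\varphi_*^{-1}M^1(\varphi_+\Theta_++\varphi_-\Theta_-).
\]
Let $\mathcal Cf$ be the Cauchy integral with jump $f$, normalized so that its values at the base points sum to zero. Take $\Theta=\sum_{k\ge0}\Theta_k$, where $\Theta_0=I$ and
\[
\Theta_k=\mathcal C\bigl[\varphi_*^{-1}M^1(\varphi_+\Theta_{k-1,+}+\varphi_-\Theta_{k-1,-})\bigr].
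\]
The sum is finite, since $\Theta_k$ is supported on $d(i,j)=k$. This is the only regular block upper triangular solution, holomorphic off $\Gamma$, whose mean over the base points is $I$. The problem is invariant under the symmetries, because a symmetry $g$ exchanges the $\pm$ sides of circles of axis $a$ exactly when $\epsilon_g(a)=-1$. Hence $\Phi$ is equivariant.

Consider $k+1$ consecutive runs, with $k\ge1$, and carry out the same recursion with their matrices $Z$ replaced by scalars $t_0,\dots,t_k\in\Delta$. Both the boundary values of $\mathcal Cf$ in $L^2(\Gamma)$ and its values at the base points are bounded by $C\|f\|_2$. By Lemma \ref{sup}, the result at a base point is an analytic function bounded by
\[
C^k\,\omega(t_0)\,\omega(t_1)^2\cdots\omega(t_{k-1})^2\,\omega(t_k).
\]
Up to a factor of modulus one, $\Theta_k(i,j)$ is a Taylor coefficient of this function, of degree $i^+$ in $t_0$ and $j^-$ in $t_k$. So \eqref{transfer} shows that $\Theta-I$ is tame. The same is true of $\varphi^{-1}T^1\varphi$. The lemma now follows from
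\begin{equation}\label{conj}
\Phi^{-1}T\Phi=\Theta^{-1}(T^0+\varphi^{-1}T^1\varphi)\Theta.\qedhere
\end{equation}
\end{proof}

The conclusions of Lemma \ref{solution} remain true for $\Phi(I+G)$, where $G$ is any constant real tame matrix supported on $x_i=x_j$. The following proof applies to every such choice. We will select $G$ in the next section.

\begin{proof}[Proof of Proposition \ref{weights}(i,ii)]
Let $H$ be the operator with kernel $h$ and measure $\mu$. It is nilpotent. For $\zeta,\theta\notin\Gamma$, define
\[
R(\cdot,\theta)=\sum_{k\ge0}H^kh(\cdot,\theta),\qquad F=\sum_{k\ge0}H^kI,\qquad
F'(\theta)=I+\int R(\eta,\theta)\,d\mu(\eta).
\]
Expand \eqref{def} according to which variables are integrated against $LA$ and which against $\mu$. The area integrals commute with $H$, since $\|h(\cdot,\theta)\|_{L^2(\Gamma)}=O(\operatorname{dist}(\theta,\Gamma)^{-1/2})$. Apart from a term independent of $L$, we find that $-P_{\mu+LA}(x)$ is the $(0,m)$ entry of
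\begin{equation}\label{schur}
\sum_{k\ge0}L^{k+1}\int F'(\zeta_0)R(\zeta_0,\zeta_1)\cdots R(\zeta_{k-1},\zeta_k)F(\zeta_k)\,dA^{k+1}.
\end{equation}

By \eqref{plemelj}, the boundary values of $F$ and $R(\cdot,\theta)$ have the form $(I\pm M)f$, while those of $F'$ and $R(\zeta,\cdot)$ have the form $f'(I\mp M)$. A function of the second kind, multiplied on the right by a solution of \eqref{jump}, has no jump. Functions of the first kind solve \eqref{jump}. Hence $F'\Phi$ and $F'F$ are constant, so $F'=D_1\Phi^{-1}$ and $F=\Phi D_2$ with $D_1,D_2$ constant, unitriangular and equivariant.

For the same reason, $\widetilde h(\zeta,\theta):=\Phi(\zeta)^{-1}R(\zeta,\theta)\Phi(\theta)$ has no jump in either variable. Its only singularity is a simple pole at $\zeta=\theta$. So $[\theta,\zeta]\widetilde h$ is bilinear, and its entries can be written $[\zeta,X_{ij}\theta]$. Equivariance under the half-turns forces $X_{ij}=S(i,j)\sigma_{x_i}\sigma_{x_j}$ for a scalar $S(i,j)$, which is real by the antipodal symmetry. Thus
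\begin{equation}\label{S}
\widetilde h_{ij}=S(i,j)\,h_{x_ix_j},\qquad
(\Phi^{-1}T\Phi)_{ij}=S(i,j)\,[\zeta,\sigma_{x_i}\sigma_{x_j}\zeta],
\end{equation}
the second identity being the residue of the first.

In \eqref{schur} the factors $\Phi^{\pm1}$ now cancel, leaving $D_1\widetilde h\cdots\widetilde hD_2$. By equivariance, $D_1$ and $D_2$ are supported on $x_i=x_j$. Since color $4$ occurs only at $0$ and $m$, replacing them by $I$ changes the $(0,m)$ entry of \eqref{schur} by a constant times $L$. So $P_{\mu+LA}(x)-\sum_JS[J]\chi_L(x_J)$ has degree at most $1$. Put $\Psi_0(i,j):=\ind[x_i\ne x_j]S(i,j)$. Replacing $S$ by $\Psi_0$ affects only the term $J=\emptyset$, which has degree $2$. This proves (i) for $s=0$. Evaluating \eqref{S} at a base point, where no $\xi_a$ vanishes, proves (ii) for $s=0$.

Define $\Psi_s$ by the triangular system \eqref{flow}. If $x_J$ is proper and nonempty then $\partial_s\Psi_s[J]=\sum_{l\notin J}\Psi_s[J\cup\{l\}]$. Together with \eqref{rec}, this shows that $\sum_J\Psi_s[J]\,\partial_L^3\chi_L(x_J)$ has equal derivatives in $s$ and $L$. It is therefore a function of $s+L$, which gives (i).

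Within a run the right side of \eqref{flow} vanishes. Let $a_d(s)$ be the maximum of $|\Psi_s|/W$ over $d(i,j)=d$, and put $a(s)=\sum_{d\ge1}a_d(s)z^d$ for $z>0$. By \eqref{flow} and \eqref{conv},
\[
a(s)\le a(0)+\int_0^s(3a+\pi a^2).
\]
Given $s$, we can choose $z$ independently of $x$ so that $a(0)$ is small enough to force $a(s)\le1$. This gives (ii).
\end{proof}

\section{Short steps}\label{s:short}

In this section we prove Proposition \ref{weights}(iii). Put
\[
\rho^2:=t^2+u^2,\qquad \Omega:=(1-t^2)^{-1/2}(1-u^2)^{-1/2}.
\]
The coefficient of $t^{2k}u^{2l}$ in $\Omega$ lies between two constant multiples of $w(k)w(l)$. Inequalities between power series are meant coefficientwise.

\begin{lemma}\label{smooth}
Let $f=\sum f_{kl}t^{2k}u^{2l}$ be positive on $[0,1]^2$, with $|f_{kl}|\le Cw(k)^3w(l)^3$. Let $K_s$ be $\cosh(s\rho)$ or $\sinh(s\rho)/\rho$. Then $f\,\Omega K_s\ge\kappa\,\Omega K_s$ for all sufficiently large $s$.
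\end{lemma}

\begin{proof}
For given $s,i,j$, let $\Lambda(p)$ be the coefficient of $t^{2i}u^{2j}$ in $p\,\Omega K_s$ divided by that in $\Omega K_s$. It suffices to show that $\liminf\Lambda(f)\ge\min_{[0,1]^2}f$ along every sequence of triples $(s,i,j)$ with $s\to\infty$.

Splitting at $k=i/2$ gives $\sum_{N\le k\le i}w(k)^3w(i-k)\le Cw(N)w(i)$. Hence discarding the terms of $f$ with $k\ge N$ or $l\ge N$ changes $\Lambda(f)$ and $\min f$ by $O(w(N))$, uniformly. So we may assume that $f$ is a polynomial. The size of the coefficients of $\Omega$ also gives
\begin{equation}\label{moments}
\Lambda(t^{2k})+\Lambda(u^{2k})\le C\sqrt{k+1}.
\end{equation}

Let $K(a,b)$ and $\Omega(a,b)$ be the coefficients of $t^{2a}u^{2b}$ in $K_s$ and $\Omega$. Choose $(a,b)$ at random with probability proportional to $K(a,b)\,\Omega(i-a,j-b)$. Then $\Lambda(t^{2k}u^{2l})$ is the expectation of
\[
\frac{K(a-k,b-l)}{K(a,b)}=\Bigl(\frac2{s^2}\Bigr)^{k+l}(a)_k(b)_l\prod_{0\le v<k+l}(2a+2b\mp1-2v),
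\]
where $(a)_k$ is a falling factorial and the sign depends on the choice of $K_s$. With $U=4a(a+b)/s^2$ and $V=4b(a+b)/s^2$, this equals $U^kV^l+O(s^{-1})(1+U+V)^{k+l}$ for fixed $k,l$. By \eqref{moments}, $\limsup\E(U^k+V^k)\le C\sqrt{k+1}$ for every $k$. So along a further subsequence $(U,V)$ converges in law, with all moments, to a limit supported in $[0,1]^2$. The corresponding limit of $\Lambda(f)$ is an average of values of $f$ on $[0,1]^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{weights}(iii), case $d=1$]
Consider two adjacent runs, of types $a$ and $b$. Let $i_0$ be the last element of the first, and put $X=\sigma_{x_{i_0}}\sigma_{x_{i_0+1}}$. If neither run is a singleton then $a\ne b$, and $X$ is a multiple of $\sigma_b$ or $\sigma_c$, where $c$ is the third color. Otherwise, assign types to the singletons so that $a\neq b$ and $X$ is a multiple of $\sigma_c$. Say that a pair $(i,j)$, with one element from each run, has type $e$ if $\sigma_{x_i}\sigma_{x_j}$ is a multiple of $\sigma_e$. We treat type $c$ first, taking $G=0$.

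Given $a,b,X$, the entry $\Psi_s(i,j)$ depends only on $k=i^+$ and $l=j^-$, and not on the lengths of the runs. We may thus regard the runs as infinite, denote the entry by $\psi_s(k,l)$, and form the traceless matrix
\[
X_s:=\sum_{k,l\ge0}\psi_s(k,l)\,(t\sigma_a)^kX(u\sigma_b)^l,\qquad t,u\in(0,1).
\]
Put $D=u\sigma_b-t\sigma_a$. Equations \eqref{conj} and \eqref{S} give
\[
[\zeta,X_0\zeta]=\frac{\varphi_b(u;\zeta)}{\varphi_a(t;\zeta)}[\zeta,X\zeta]-\vartheta(\zeta)[\zeta,D\zeta],
\]
where $\vartheta$ is the scalar version of $\Theta_1$. Equation \eqref{flow} says that $\partial_sX_s$ is the traceless part of $t\sigma_aX_s+X_su\sigma_b$, which is $\frac12(X_sD-DX_s)$.

Let $\zeta$ be an eigenvector of $D$ with eigenvalue $\rho=\pm\sqrt{t^2+u^2}$. It represents the point $(ue_b-te_a)/\rho$, which for generic $t,u$ is not a crossing, so we may take boundary values there. We obtain
\begin{equation}\label{eigen}
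[\zeta,X_s\zeta]=e^{s\rho}E\,[\zeta,X\zeta],\qquad E:=\varphi_b(u;\zeta)/\varphi_a(t;\zeta).
\end{equation}
Each circle contributes a factor to $E$. This factor is the same whichever side's formula in \eqref{phi} is used, because $t\xi_a=u\xi_b$ at $\zeta$. The equators of axes $a,b,c$ contribute respectively
\begin{equation}\label{factors}
\frac{\rho+\jb u}{\sqrt{1-t^2}},\qquad \frac{\rho+\jb t}{\sqrt{1-u^2}},\qquad
\frac{\rho\jb t+t^2}{\rho\jb u-u^2}=\frac{(\rho+\jb t+\jb u)^2}{2(1+\jb t\jb u)}.
\end{equation}
For the first, substitute $y^{-1}=u/(\rho+t)$ and $ur(u)=\jb u-1$ into \eqref{phi} to get $\varphi_b^\gamma=(\rho+\jb u)/(1+t)$ on the $-$ side. The second is similar. For the third, use
\[
\frac{1+r(t)y}{1-r(t)y}=\frac{1+\ii t\operatorname{Im}y}{\jb t-t\operatorname{Re}y},\qquad |y|=1;
\]
the numerators for $\varphi_a^\gamma$ and $\varphi_b^\gamma$ agree. A circle of mass $\eps$ contributes one of \eqref{factors} evaluated at $(\eps t,\eps u,\eps\rho)$.

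Thus $E=\Omega\sum_kf_k\rho^k$, a finite sum starting at $k=0$, in which each $f_k$ is even in $t$ and $u$ and positive on $[0,1]^2$. Since $\operatorname{Re}\jb t\ge\kappa|\jb t|$, the denominator $1+\jb t\jb u$ is bounded away from zero on $\Delta^2$. Hence $|(1+t\partial_t)(1+u\partial_u)f_k|\le C\omega(t)\omega(u)$ there, and by \eqref{transfer} each $f_k$ satisfies the hypothesis of Lemma \ref{smooth}. Write $e^{s\rho}E=\alpha_s+\rho\beta_s$, with $\alpha_s,\beta_s$ power series in $t^2,u^2$. Each of them is a sum of terms $(t^2+u^2)^lf_k\Omega K_s$, one of which has $l=0$. So $\alpha_s,\beta_s\ge\kappa\Omega$ for large $s$.

A traceless matrix having the same eigenvectors as $D$ is a multiple of $D$. Hence \eqref{eigen}, for both signs of $\rho$, shows that
\[
X_s-\alpha_sX-\tfrac12\beta_s(XD-DX)
\]
is a multiple of $D$. Take the $\sigma_c$ component. The pairs of type $c$ have generating function $\alpha_s$ if $X$ is a multiple of $\sigma_c$, and $t\beta_s$ if it is a multiple of $\sigma_b$. This proves the claim for type $c$.

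Call $(i,j)$ \df{frozen} if it has type $b$ and $i=i_0$. Then $x_i\cdots x_j$ uses only two colors, and $\Psi_s(i,j)$ does not depend on $s$. We now choose $G$. If $(i_0,j+1)$ is frozen and $j>i_0$, put $G(i_0,j):=\Psi_0(i_0,j+1)-W(i_0,j+1)$. Do this for all adjacent runs, and let all other entries of $G$ be zero. Then $G$ is tame and is supported on $x_i=x_j$. Among pairs with $d=1$, passing to $\Phi(I+G)$ subtracts $G(i_0,j)$ from $\Psi_0(i_0,j+1)$ and adds it to $\Psi_0(i_0-1,j)$. These changes cancel in \eqref{flow}, so the pairs of type $c$ are unaffected for all $s$. Every frozen pair now has $\Psi_s=W$. (This includes $(i_0,i_0+1)$, where both sides are $1$.)

Finally, if $(i,j)$ has type $a$ then $j^-$ is odd, and $\partial_s\Psi_s(i,j)=\Psi_s(i,j-1)$. If it has type $b$ and is not frozen, then $\partial_s\Psi_s(i,j)=\Psi_s(i+1,j)$. In both cases the pair on the right has type $c$. So from some time on the derivative is at least $\kappa W(i,j)$, while the value at that time is at least $-CW(i,j)$ by (ii). The claim follows.
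\end{proof}

\begin{proof}[Proof of Proposition \ref{weights}(iii), case $d\ge2$]
We use induction. Let $s'$ exceed $s_1,\dots,s_{d-1}$. For $s\ge s'$, all entries of $\Psi_s$ at distance less than $d$ are nonnegative, and by \eqref{flow} nondecreasing. Fix runs $R,R'$ at distance $d$, other than the pair $\{0\},\{m\}$. We regard $\Psi_s$ and $W$ as vectors indexed by the pairs $(i,j)\in R\times R'$ with $x_i\ne x_j$. Then $\partial_s\Psi_s=\cL\Psi_s+F_s$, where
\[
\cL f(i,j):=f(i+1,j)+f(i,j-1),\qquad F_s(i,j):=\sum_l\Psi_s(i,l)\Psi_s(l,j).
\]
Terms outside the index set are omitted, and $l$ ranges over the positions strictly between $R$ and $R'$.

Let $a,b$ be the types of $R,R'$. Here we give a singleton $\{n\}$ any type other than $x_n$, and we give $\{0\}$ or $\{m\}$ the type of the other run. Then $a$ does not occur in $R$, nor $b$ in $R'$. The run after $R$ begins with $a$ unless $R=\{0\}$, and the run before $R'$ contains $b$ unless $R'=\{m\}$. So the following sums, over positions between $R$ and $R'$, are nonempty:
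\[
Y_s(i,j):=\begin{cases}
\sum_{l:\,x_l=a}\Psi_s(i,l)\Psi_s(l,j),&a=b;\\[2pt]
\sum_{l<l':\,x_l=a,\;x_{l'}=b}\Psi_s(i,l)\Psi_s(l,l')\Psi_s(l',j),&a\ne b.
\end{cases}
\]
By induction and \eqref{conv}, $Y_{s'}\ge\kappa W$. By \eqref{flow}, $\partial_sY_s\ge\cL Y_s$ for $s\ge s'$. Hence $Y_{s'+\tau}\ge\kappa e^{\tau\cL}W$ for $\tau\ge0$.

We have $F_{s+1}(i,j)\ge Y_s(i,j)$ for $s\geq s'$ unless $(x_i,x_j)=(b,a)$. This is clear if $a=b$. If $a\ne b$ and $x_i\ne b$, then \eqref{flow} gives $\Psi_{s+1}(i,l')\ge\sum_l\Psi_s(i,l)\Psi_s(l,l')$, and the case $x_j\ne a$ is similar. Suppose next that $(x_i,x_j)=(b,a)$ and $i^+=j^-=0$. Then the run before $R'$ contains the third color, so $F_s\ge\kappa W=\kappa e^{\tau\cL}W$ at this pair. Call the other pairs with $(x_i,x_j)=(b,a)$ \df{exceptional}, and let $Q$ be multiplication by the indicator of the non-exceptional pairs. We have shown that $F_{s'+1+\tau}\ge\kappa\,Qe^{\tau\cL}W$. Using (ii) at time $s'+1$, we get
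\[
\Psi_{s'+1+\tau}\ge-Ce^{\tau\cL}W+\kappa\int_0^\tau e^{(\tau-v)\cL}Qe^{v\cL}W\,dv.
\]

The matrix $\cL$ never joins two exceptional pairs. Hence $\sum_{p=0}^k\cL^pQ\cL^{k-p}\ge\frac{k+1}3\cL^k$ for $k\ge1$, and the integral equals
\[
\sum_{k\ge0}\frac{\tau^{k+1}}{(k+1)!}\sum_{p=0}^k\cL^pQ\cL^{k-p}W\ \ge\ \tau QW+\frac\tau3(e^{\tau\cL}-I)W.
\]
At exceptional pairs $\cL W\ge W$, so for $\tau\ge1$ this is at least $\frac\tau6e^{\tau\cL}W$. Therefore $\Psi_{s'+1+\tau}\ge(\kappa\tau/6-C)e^{\tau\cL}W\ge W$ for all large $\tau$.
\end{proof}

\section{Long steps}\label{s:long}

Entries of $\Psi_s$ that span many runs may still be negative. We absorb them by an induction in the style of the Lov\'asz local lemma \cite{el}. A stretch with many runs contains every proper word of a suitable length as a subsequence. Summing over these words produces a power of $L$, by the $2$-dependence of $\chi_L$.

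\begin{proof}[Proof of Proposition \ref{positive}]
Fix $s\ge\max(s_1,\dots,s_8)$, write $\Psi=\Psi_s$ and $\chi=\chi_L$, and let $L\ge1$. We first show that if $L$ is large, independently of $x$, then
\begin{equation}\label{goal}
\sum_J\Psi[J]\chi(x_J)\ge0.
\end{equation}

View $J$ as an increasing path from $0$ to $m$. A step $(i,j)$ is \df{short} if $d(i,j)\le8$, and \df{long} otherwise. Short steps have nonnegative weight. Reading from the left, divide the path into \df{moves}. A move is either one short step, or a long step together with the next two steps (fewer only if the path reaches $m$ first).

For a word $v$ put $g_0(v):=\chi(v)$, and for $j\ge1$ put
\[
g_j(v):=\sum\Psi(0,j_1)\Psi(j_1,j_2)\cdots\Psi(j_k,j)\;\chi(x_{j_1}\cdots x_{j_k}x_jv),
\]
summed over the paths from $0$ to $j$ that consist of complete moves. When $j=m$ we allow only $v=\emptyset$, and read $x_jv$ as the empty word. Thus $g_m(\emptyset)$ is the sum in \eqref{goal}. By Lemma \ref{signed}, for $i<m$ we have $g_i(v)=0$ unless $x_iv$ is proper, and
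\begin{equation}\label{cut}
g_i(v*)=Lg_i(v),\qquad g_i(*^kv)=L^{k-2}g_i(\emptyset)\chi(v)\quad(k\ge2).
\end{equation}
Split $g_j=g_j^0+g_j^1$, where $g_j^0$ collects the paths whose last move is one short step:
\begin{equation}\label{short}
g_j^0(v)=\sum_{i:\,(i,j)\text{ short}}\Psi(i,j)\,g_i(x_jv).
\end{equation}
We prove by induction on $j$ that $|g_j^1|\le\frac12g_j^0$, so that $g_j\ge\frac12g_j^0\ge0$. Fix $j$ and $v$, and put
\[
\Sigma_d:=\chi(x_jv)\sum_{i:\,d(i,j)=d}W(i,j)\,g_i(\emptyset)\ \ge0.
\]

A move from $i$ to $j$ that begins with a long step contributes its weight times $g_i(yx_jv)$, where $y$ has two letters, or at most two if $j=m$. Since $g_i\ge0$, \eqref{cut} gives $g_i(yx_jv)\le g_i(\emptyset)\chi(x_jv)$. By Proposition~\ref{weights}(ii) and \eqref{conv}, the absolute weights of these moves sum to at most $C^{d(i,j)}W(i,j)$. Hence
\begin{equation}\label{upper}
|g_j^1(v)|\le\sum_{d\ge9}C^d\,\Sigma_d.
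\end{equation}

Now fix $d\ge9$ and let $k=\lfloor d/2\rfloor-1$. Applying \eqref{short} and the inductive hypothesis $k$ times gives
\[
g_j^0(v)\ge2^{-k}\sum\Psi(i,l_1)\Psi(l_1,l_2)\cdots\Psi(l_k,j)\;g_i(x_{l_1}\cdots x_{l_k}x_jv),
\]
summed over all $i<l_1<\dots<l_k<j$ joined by short steps. Keep only the terms with $d(i,j)=d$. Group the $2k$ runs after that of $i$ into $k$ consecutive pairs, and require $l_p$ to lie in the $p$th pair. Every step then has distance between $1$ and $4$. Since $2k\le d-2$, none of these runs is a singleton, so each pair contains all three colors. Let $y\in[3]^k$ be any word with $x_iyx_j$ proper. By Proposition \ref{weights}(iii) and \eqref{conv}, the choices with $x_{l_1}\cdots x_{l_k}=y$ have total weight at least $\kappa^dW(i,j)$. For all other $y$ we have $g_i(yx_jv)=0$. Summing over $y$ and using \eqref{cut},
\[
g_j^0(v)\ge\kappa^dL^{k-2}\,\Sigma_d\ge\kappa^dL^{d/9}\,\Sigma_d.
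\]
With \eqref{upper} this gives $|g_j^1(v)|\le g_j^0(v)\sum_{d\ge9}(C/\kappa)^dL^{-d/9}$. For large $L$ the sum is at most $\frac12$. This completes the induction and proves \eqref{goal}.

It remains to remove the terms of low degree. Write $p_x(L):=P_{\mu+(s+L)A}(x)$. The sum in \eqref{goal} is a polynomial divisible by $L^3$. So by Proposition \ref{weights}(i), $p_x(L)$ is at least the sum of its terms of degree at most $2$. This holds for all nonempty words, trivially so for improper ones. Apply it to $xy$, and sum over $y\in[3]^N$. By Lemma \ref{signed}, the resulting polynomial is $(|\mu|+s+L)^Np_x(L)$. For fixed $x$ and $L$, its terms of degree at most $2$ are $O\bigl(N^2(|\mu|+s)^N\bigr)$. Dividing by $(|\mu|+s+L)^N$ and letting $N\to\infty$ gives $p_x(L)\ge0$.
\end{proof}

\section{Markov chains and finitary factors}\label{s:markov}

We use the insertion procedure of \cite{hl} to find regeneration points. We also use the following theorem of Angel and Spinka \cite{as}. A stationary, irreducible, aperiodic Markov chain on a countable space, whose return times have exponential tails, is a finitary factor of an i.i.d.\ process with a coding radius that has exponential tails.

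\begin{proof}[Proof of Theorem \ref{finitary}]
Let $X$ be the standard coloring with $(k,q)=(1,4)$ or $(2,3)$. Let a word evolve in continuous time, with each insertion of a letter that keeps it proper occurring at rate $1$. The total rate depends only on the length, and $B$ counts insertion orders. So if the initial word has the law of $(X_1,\dots,X_n)$, then the word at time $1$, given its length $N$, has the law of $(X_1,\dots,X_N)$.

Run the same dynamics for unit time in every gap of the infinite sequence $X$. Let $G_i$ be the word consisting of $X_i$ and the letters inserted between $X_i$ and $X_{i+1}$. The lengths of the $G_i$ are i.i.d.\ geometric variables. The finite evolution above produces $G_1\cdots G_{n-1}$, together with letters at the two ends whose number has a law not depending on $n$. By the weak law of large numbers for $X$, the frequency of any fixed word in $G_1\cdots G_{n-1}$ therefore converges in probability to its probability under $X$.

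Let $z=1342$ if $q=4$, and $z=12321$ if $q=3$. Call $i$ \df{marked} if
\[
G_iG_{i+1}\cdots G_{i+k}X_{i+k+1}=z.
\]
There are exactly two proper words of length $k+2$ with the same first and last letters as $z$. They are $132$ and $142$ if $q=4$, and $1231$ and $1321$ if $q=3$. Each becomes $z$ by a single insertion, in exactly one way. Hence, given $X$, the probability that $i$ is marked is a positive constant times the indicator that $X_i$ and $X_{i+k+1}$ are the first and last letters of $z$. It does not involve the $k$ letters between them.

By $k$-dependence, the collections $\bigl(X_i,(G_j)_{j<i}\bigr)$ and $(G_j)_{j>i+k}$ are independent. By the last paragraph, they remain so conditional on $i$ being marked. Two different occurrences of $z$ share at most one letter, so marks are at least $k+1$ apart. Thus the first collection determines the earlier marks, and the second determines the later ones. It follows that cutting $G_1G_2\cdots$ just before each marked $G_i$ produces, after an initial segment, a sequence of i.i.d.\ pieces.

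The marks at multiples of $2k+2$ are independent and have positive probability, and the lengths of the $G_i$ have exponential moments. So the length of a piece has exponential tails. It takes every sufficiently large value with positive probability, since there may be no insertions between two marked copies of $z$.

The part of the current piece read so far is therefore an irreducible aperiodic Markov chain on a countable set of words, whose return times have exponential tails. In its stationary version, the last letters form a process with the same word frequencies as $G_1G_2\cdots$, and hence with the law of $X$. This proves the first assertion, and the second follows from the theorem of Angel and Spinka.
\end{proof}

\section*{Open Problems}

\begin{enumerate}[(i)]
\item With $\eps=0$, is $P_{\mu+LA}$ nonnegative for every $L\ge0$? The case $L=0$ would give a coloring built from the three equators alone.
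\item Describe all stationary $k$-dependent $q$-colorings for the critical pairs. Are the standard colorings the only ones in which two-colored words have superexponentially small probability?
\item What is the largest density of a stationary $2$-dependent subset of $\Z$ with no two adjacent elements? By Theorem \ref{marginals} it exceeds $1/3$.
\item Does the conclusion of Theorem \ref{finitary} hold for the colorings of Theorem \ref{main} with $\delta>0$?
\end{enumerate}

\end{document}
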